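# Classification of ancient Allen–Cahn flows asymptotic to spheres and necks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an ancient solution of $u_t=\Delta u+u-u^3$ whose blow-down is a multiplicity-one cylinder $S^k\times\mathbb R^{n-1-k}$ is monotone in time and $O(k+1)$-invariant. For the sphere, it is the solution of del Pino and Gkikas. For the neck $S^{n-2}\times\mathbb R$, it is a shrinking cylinder, the unique paraboloidal traveling wave of its speed, or a member of a single one-parameter family of ancient ovals, which we construct. This classifies the ancient solutions of entropy less than 2 in $\mathbb R^2$, and those of entropy at most that of the cylinder in $\mathbb R^3$.

## 1. Introduction

Let $n\ge2$, $W(u)=\frac14(1-u^2)^2$ and $f=-W'$. An *ancient solution* is a solution of
$$u_t=\Delta u+f(u),\qquad |u|\le 1,$$
on $\mathbb R^n\times(-\infty,0]$. We extend it forward to all times. The *planar* solutions are $w(e\cdot x-a)$, where $|e|=1$ and $w(s)=\tanh(s/\sqrt2)$. Put $\sigma=\int w'^2$ and
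$$d\mu_t=\sigma^{-1}\big(\tfrac12|\nabla u|^2+W(u)\big)dx,\qquad 
\Theta((x_0,t_0),r)=\int\frac{e^{-|x-x_0|^2/4r^2}}{(4\pi r^2)^{(n-1)/2}}\,d\mu_{t_0-r^2}.$$
The *entropy* is $\lambda(u)=\sup\Theta$. If it is finite, the large-scale parabolic rescalings of $\mu_t$ subconverge to self-shrinking Brakke flows, called *blow-downs*.

For $1\le k\le n-1$ write $x=(x',y)\in\mathbb R^{k+1}\times\mathbb R^{n-1-k}$, and let $\Gamma_k=\{|x'|^2=-2kt\}$ be the shrinking cylinder. Its entropy $\lambda_k$ satisfies $2>\lambda_1>\dots>\lambda_{n-1}>\sqrt2$. We call $u$ *$k$-cylindrical* if $\lambda(u)<\infty$ and some blow-down is a rotation of $\Gamma_k$ with multiplicity one.

### Previous results

Del Pino and Gkikas [dPG1] constructed radial ancient solutions with any number of shrinking spherical layers. Let $S_n$ be their one-layer solution, translated so that $S_n(0,0)=0$. Chen, Guo, Hamel, Ninomiya and Roquejoffre [CGHNR] constructed axially symmetric traveling waves of every speed. Further waves were constructed in [dPKW, Ta].

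Much less is known about rigidity. Gui [G] proved that monotone traveling waves in $\mathbb R^2$ are even. Nguyen and Wang [NW] proved a Brakke-type regularity theorem and a gap theorem for the planar solution. The parabolic De Giorgi conjecture (see [BG]) predicts that ancient solutions monotone in a space direction are traveling waves. To my knowledge, no nonplanar ancient solution has been characterized by its blow-down, and the uniqueness of $S_n$ and of the waves of [CGHNR] was open.

For mean curvature flow, ancient asymptotically cylindrical flows were classified in [ADS, BC, CHH, CHHW] for necks, and by Bamler and Lai [BL] in general; see also [CH]. These theorems describe only the large-scale limits of an Allen–Cahn solution. They do not see regions where the curvature is comparable to the inverse layer width, such as the tip of a wave. Nor do they distinguish solutions with the same limits.

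### New results

When $u_t>0$, define the *arrival time* $T_u(x,s)$ by $u(x,T_u(x,s))=s$. We always take $|s|\le\beta:=9/10$.

**Theorem A.** *Let $u$ be $k$-cylindrical. After a rigid motion, a time translation and possibly a change of sign, the following hold.*

1. *We have $u_t>0$, $u$ is radial in $x'$, and $\Gamma_k$ is its only blow-down.*
2. *If $k=n-1$, then $u=S_n$.*
3. *If $k=n-2$, then $u$ is one of the following.*
   - *The cylinder $Z=S_{n-1}(x',t)$.*
   - *A traveling wave $U_c(|x'|,y-ct)$. There is exactly one for each $c>0$, and it is the wave of [CGHNR].*
   - *An oval: a solution that is even in $y$, has $u(0,0)=0$, has compact sets $\{u(\cdot,t)\le0\}$, and satisfies*
$$T_u(x,s)=T_Z(x,s)-\frac{y^2-|x'|^2/k+o(|x|^2)}{4\log|x|}\qquad(|x|\to\infty).\tag{1}$$

*Ovals exist and form a single one-parameter family. Together with $S_n$ and $Z$ they form an arc with endpoints $S_n$ and $Z$, in the topology of locally uniform convergence.*

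**Corollary B.** *Let $u\not\equiv\pm1$ be a nonplanar ancient solution. Up to the same symmetries:*

1. *If $n=2$ and $\lambda(u)<2$, then $u=S_2$.*
2. *If $n=3$ and $\lambda(u)\le\lambda_1+\delta_0$, where $\delta_0>0$ is universal, then $u$ is $S_3$, $Z$, some $U_c$, or an oval.*
3. *If $n=3$, $\lambda(u)<2$ and $\partial_3u>0$, then $u$ is some $U_c$. Thus the parabolic De Giorgi conjecture holds in $\mathbb R^3$ below entropy 2.*

The bound in (1) of the corollary is sharp, by the two-layer solution of [dPG2]. The multi-layer spheres of [dPG1] show that Theorem A needs multiplicity one. For $k<n-2$ we prove symmetry and determination by finitely many parameters, but we do not list the solutions.

The main step is Theorem 7. It says that at large scales the difference of two arrival times is, to leading order, a polynomial of degree at most two. This holds however small the difference is, and uniformly up to the singular axis. The reason is that a parallel surface is a strict barrier, with a gain that grows with the curvature. So the difference cannot concentrate where the curvature is large (Lemma 6).

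We borrow several standard devices: the sliding method, the half-relaxed limits of Barles and Perthame, L. Simon's blow-up proof of Hölder estimates, and the neutral-mode computation of [ADS]. Matching leading modes is also the strategy of [ADS, BL].

## 2. Conventions and quoted results

We write $X=(x,t)$, $|X|=\max(|x|,|t|^{1/2})$ and $P_\ell(X_0)=\{|X-X_0|<\ell\}$. The *band* of $u$ is $\{|u|\le\beta\}$. Note that $f'\le-1$ outside $(-\beta,\beta)$. All derivatives of ancient solutions are uniformly bounded.

A *limit at scale $\ell_j\to\infty$* is a limit of the rescaled energy measures of $u_j(\ell_jx,\ell_j^2t)$. We pass to subsequences freely and often omit $j$.

**(Q1)** [BG, I, To, TT]. Ancient solutions satisfy $\frac12|\nabla u|^2\le W(u)$. So do solutions with initial data $w(d)$, $|\nabla d|\le1$. Under this inequality $\Theta(X,r)$ is nondecreasing in $r$. For an ancient solution of finite entropy it tends to $\lambda(u)$ as $r\to\infty$.

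A sequence of such solutions with bounded entropy subconverges, at any scales $\ell_j\to\infty$, to an integral Brakke flow, and $\Theta$ converges. Off the space-time support, the rescaled functions converge locally uniformly to $\pm1$, the *phase*. Almost everywhere on the support, the multiplicity is odd exactly where the phase changes.

**(Q2)** [NW, Theorem 1.1]. Suppose the limit is smooth with multiplicity one in a space-time neighbourhood of a point of its support. Then in a smaller neighbourhood, for each $b<1$ and large $j$, each rescaled level set $\{u_j=s\}$, $|s|\le b$, is a single graph on which $\nabla u_j\ne0$. These graphs are bounded in parabolic $C^{2,\alpha}$.

It follows that limit flows are unit-regular. Indeed, a multiplicity-one tangent plane separates different phases, so it cannot vanish, and Brakke's regularity theorem applies.

**(Q3)** [CIM]. A varifold self-shrinker of bounded entropy that is sufficiently close to a round cylinder, in the weak sense, is a round cylinder.

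**(Q4)** [BL]; for necks, [CHHW]. An ancient unit-regular integral Brakke flow with a multiplicity-one cylindrical tangent flow at $-\infty$ is convex, noncollapsed, and smooth until its extinction time, if it has one.

We call the flows in (Q4) *convex flows*. Such a flow is the graph $t=\mathcal T(x)$ of a continuous function on $\mathbb R^n$. At regular points $|\nabla\mathcal T|=1/H>0$. At singular points the tangent flows are cylinders and $\nabla\mathcal T=0$. For $\Gamma_k$ the function is $\mathcal T_k=-|x'|^2/2k$.

## 3. Analysis near a smooth interface

**Lemma 1.** *Let $u$ be a solution and $v$ a bounded subsolution in $P=P_\ell(X_0)$, where $\ell\le\infty$. Let $E$ be the set where $u\le s\le v$ for some $|s|\le\beta$. Then*
$$(v-u)(X_0)\le C\sup_{X\in E\cap P}e^{-c|X-X_0|}(v-u)(X)+Ce^{-c\ell}\sup_P(v-u)^+,$$
*where an empty supremum is zero.*

*Proof.* On $\{v>u\}\setminus E$ we have $(\partial_t-\Delta+1)(v-u)\le0$. For $t\le t_0$, compare with a multiple of the supersolution $\zeta(X-X_0)$, where $\zeta=e^{-t/2}+\sum_i\cosh(x_i/2)$. ∎

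In particular, $1-|u|$ and the derivatives of $u$ decay exponentially with the distance from the band.

**Lemma 2.** *(i) An ancient solution with $\lambda(u)\le1$ is $\pm1$ or planar.*

*(ii) Suppose the hypothesis of (Q2) holds at the origin, at scale $\ell$. Let $d$ be the signed distance to $\{u(\cdot,t)=0\}$, and let $\phi=u-w(d)$. There are $c,\vartheta>0$ such that in $P_{c\ell}$*
$$|\phi|+|\nabla\phi|+|D^2\phi|+|\phi_t|\le C\ell^{-1-\vartheta}e^{-c|d|},\qquad |d_t-\Delta d|\le C\ell^{-1-\vartheta}\ \text{ on }\{d=0\}.$$

*Proof.* (i) A blow-down is empty or a multiplicity-one plane. In the first case $\Theta\equiv0$. In the second, (Q2) at scales tending to infinity shows that all level sets are static hyperplanes. Hence $u$ is planar.

(ii) By monotonicity of $\Theta$, unscaled limits about band points have entropy at most 1, so they are planar. With Lemma 1 this gives $\phi\to0$ uniformly. It also shows that $|\nabla u|\ge c$ on the band. Hence all derivatives of the nodal graph are bounded, and all derivatives of $\phi$ are $O(e^{-c|d|})$.

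Put $h=d_t-\Delta d$, which is $O(1/\ell)$ by (Q2). Then
$$\phi_t-\Delta\phi-\big(f'(w(d))+O(\phi)\big)\phi=-h\,w'(d),\qquad \phi=0\text{ on }\{d=0\}.\tag{2}$$
Let $B(s)=w(s)+\mu(1+e^{-2s^2})$ with $\mu>0$ small. Since $-w''-f'(w)w=2w^3$, we have $B\ge\mu$ and $-B''-f'(w)B\ge c>0$ on $[0,\infty)$. On each side of $\{d=0\}$, use $B(|d|)$ and $B(|d|)\zeta(\kappa(X-X_0))$ as barriers, with $\kappa$ small. In a smaller cylinder this gives
$$|\phi|\le C\sup|h\,w'(d)|+Ce^{-c\ell}.\tag{3}$$
In particular $\phi=O(1/\ell)$.

Now centre coordinates at a nodal point, with $\nabla d(0)=e_n$, and let $a=\ell^{1/4}$. On $P_a$ we have $d=x_n+O(a^2/\ell)$ and $h=h(0)+O(\ell^{-1}(a/\ell)^\alpha)$. Multiply (2) by $w'(x_n)$ times a product cutoff at scale $a$, and integrate by parts. Since $w'''+f'(w)w'=0$,
$$|h(0)|\le C\ell^{-1}\big(a^{-2}+a^2/\ell+(a/\ell)^\alpha\big).$$
Thus $|h|\le C\ell^{-1-\vartheta}+C|d|\ell^{-2}$, and (3) gives $\phi=O(\ell^{-1-\vartheta})$. Interpolation gives the remaining bounds, with a smaller $\vartheta$. ∎

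We next linearize at arbitrarily small amplitude. Suppose that near the origin $u_j$ and $v_j$ converge at scale $\ell_j\to\infty$ to smooth multiplicity-one graphs through the origin, with phase $+1$ above. Write their unscaled level sets as $x_n=\gamma^s_u(P)$ and $x_n=\gamma^s_v(P)$, where $P=(\xi,t)\in\mathbb R^{n-1}\times\mathbb R$. Put
$$G(P,s)=\gamma_u^s(P)-\gamma_v^s(P).$$
Let $\gamma$ be the limit graph of $v_j$. Let $J$ be the linearization at $\gamma$ of the operator $\gamma_t-\Delta\gamma+D^2\gamma(\nabla\gamma,\nabla\gamma)/(1+|\nabla\gamma|^2)$.

**Proposition 3.** *Let $0<\delta_j=o(\ell_j)$. The following hold near the origin at scale $\ell$.*

*(a) Suppose $G\le C\delta$ and $v-u\le\delta\ell^C$. Define*
$$\bar g(P)=\sup\Big\{\limsup_j\delta_j^{-1}G_j(\ell_j\xi_j,\ell_j^2t_j,s_j):(\xi_j,t_j)\to P,\ |s_j|\le\beta\Big\}\in[-\infty,\infty).$$
*Then $J\bar g\le0$ in the viscosity sense.*

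*(b) Suppose $|G|\le C\delta$ and $|u-v|\le\delta\ell^C$. Then, in a smaller neighbourhood,*
$$|G(P,s)-G(P',s')|\le C\delta\Big(\frac{1+|P-P'|}{\ell}\Big)^{1/2}.\tag{4}$$
*The rescaled functions $G/\delta$ subconverge uniformly to a solution of $Jg=0$ that is independent of $s$.*

*Proof.* (a) Suppose not. Then there are a small closed box $Q$ and a smooth $g$ such that $Jg>0$ near $Q$, $\bar g<g$ near $\partial Q$, and $\bar g>g$ at an interior point.

For $\theta\in[0,1]$, let $\Sigma^\theta$ be the graph of $\gamma_v^0+\theta\delta g(\xi/\ell,t/\ell^2)$. Use Fermi coordinates $(\xi,d)$ about $\Sigma^\theta$, for $|d|\le c\ell$. In these coordinates the heat operator is
$$\partial_t-\partial_d^2-a^{ij}_\theta\partial_{ij}+b^i_\theta\partial_i+h_\theta\partial_d ,$$
where $h_\theta=d_t-\Delta d$. The graphs have bounded slope, their second space derivatives and first time derivative are $O(1/\ell)$, and their higher derivatives are bounded. Therefore
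$$|\partial_\theta a_\theta|+|\partial_\theta b_\theta|\le C(1+|d|)\frac\delta\ell,\qquad 
\partial_\theta h_\theta=-\frac{\delta}{\ell^2}\Big(\frac{Jg}{\sqrt{1+|\nabla\gamma|^2}}+o(1)+O(|d|/\ell)\Big).$$

Write $v=V(\xi,d,t)$ in the coordinates of $\Sigma^0$. Let $\tilde v$ be the function given by the same $V$ in the coordinates of $\Sigma^1$. Then $|\tilde v-v|\le C\delta$. By Lemma 2, the quantities $V_i$, $V_{ij}$ and $V_d-w'(d)$ are $O(\ell^{-1-\vartheta}e^{-c|d|})$. Subtracting the equation of $v$, we obtain uniformly
$$\tilde v_t-\Delta\tilde v-f(\tilde v)=-\frac\delta{\ell^2}\Big(\frac{w'(d)\,Jg}{\sqrt{1+|\nabla\gamma|^2}}+o(1)\Big).$$
Since $f'\le-1$ off the band, $v_i=\tilde v-i\mu\delta\ell^{-2}$ is a subsolution for $i=1,2$ and a small fixed $\mu>0$. Its level sets are the graphs $\gamma_v^s+\delta(g+o(1))$.

Consider the set $E$ of Lemma 1 for the pair $(u,v_1)$. It is empty over a neighbourhood of $\partial Q$. It lies within $o(\ell)$ of $\Sigma^0$, because $G\le C\delta$. On the boundary of the region $\{|d|\le c\ell/2\}$ over $Q$, Lemma 1 therefore gives $v_1-u\le Ce^{-c'\ell}\delta\ell^C$, and hence $v_2\le u$. By comparison, $v_2\le u$ throughout this region. So $\bar g\le g$ inside $Q$, a contradiction.

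(b) By (a), applied in both directions, it suffices to prove (4). Take concentric boxes $Q'\subset Q$ of sizes $c\ell$ and $2c\ell$. Let $m(P)$ be the distance from $P$ to the complement of $Q'$. Maximize
$$\frac{m(P)^{1/2}\,|G(P,s)-G(P',s')|}{\delta\,(1+|P-P'|)^{1/2}}$$
over $P\in Q'$, $P'\in Q$ and $s,s'$. Suppose that the maximum tends to infinity.

At a maximum put $a=1+|P-P'|$ and $\omega=|G(P,s)-G(P',s')|$. Then $m(P)/a\to\infty$ and $\omega\ge\delta\ell^{-1/2}$. Translate $v$ vertically so that $G(P,s)=0$, and move the origin to the common point of the two $s$-levels over $P$. By maximality,
$$|G(P'',s'')|\le\omega\big((1+|P''|)/a\big)^{1/2}\quad\text{on }Q.$$
The corresponding two-point bound holds, with a factor $\sqrt2$, within distance $m(P)/2$ of the origin. As $\nabla u$ and $\nabla v$ are bounded, Lemma 1 gives
$$|u-v|\le C\omega(1+|X|/a)^{1/2}\qquad\text{for }|X|\le c'\ell.$$

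Suppose $a\to\infty$. At scale $a$, both solutions converge to the same static plane, so $\omega=o(a)$. Apply (a) with $(a,\omega)$ in place of $(\ell,\delta)$. Then $G/\omega$ converges to a nonconstant entire solution of a constant-coefficient heat equation, with sublinear growth. This is impossible.

Suppose $a$ stays bounded. Both solutions converge to the same planar solution $w(d)$, and $\omega\to0$. The quotient $(v-u)/\omega$ converges to a solution $\varphi\not\equiv0$ of $\varphi_t=\Delta\varphi+f'(w(d))\varphi$, with $\varphi(0)=0$. It has sublinear growth and, by the barrier of Lemma 1, decays exponentially in $d$.

On each normal line, split $\varphi$ into a multiple of $w'$ and an orthogonal part $\varphi^\perp$. The coefficient of $w'$ is caloric with sublinear growth, so it is constant. By the spectral gap of $-\partial_d^2-f'(w)$, the function $\|\varphi^\perp\|^2_{L^2(\mathbb R)}$ is a subsolution of $\partial_t-\Delta+c$ with $c>0$. It has polynomial growth, so it vanishes. Thus $\varphi$ is a multiple of $w'(d)$. Since $\varphi(0)=0$, we get $\varphi\equiv0$, a contradiction. ∎

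## 4. Compactness and monotonicity

Let $\mathcal C_k$ be the set of $k$-cylindrical solutions with phase $-1$ inside the cylinder, and let $\mathcal C=\bigcup_k\mathcal C_k$. These sets are invariant under translations.

**Lemma 4.** *Let $u_j$ be as in (Q1), defined for $t\ge-t_j$. Suppose they converge to a cylinder $\Gamma_k$, with phase $-1$ inside, at scales $1\ll s_j\ll\sqrt{t_j}$.*

- *Every limit at scales $1\ll\ell_j\ll s_j$ is empty, a static multiplicity-one plane, or a convex flow with phase $-1$ inside.*
- *Every unscaled limit is $\pm1$, planar, or in $\mathcal C$.*

*In particular, both conclusions hold for arbitrary $u_j\in\mathcal C$ and $\ell_j\to\infty$.*

*Proof.* In the unscaled case put $\ell_j=1$. Fix $\epsilon>0$ smaller than the constant in (Q3). Let $s_j'\ge\ell_j$ be minimal such that, for all $s\in[s_j',s_j]$, the measure $\mu_{-s^2}$ rescaled by $s$ is $\epsilon$-close to a rotation of the time $-1$ slice of $\Gamma_k$. Then $s_j/s_j'\to\infty$.

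By (Q3) and (Q4), every limit at scales in $[s_j',s_j]$ that tend to infinity is a convex flow. Its time $-1$ slice encloses the origin. Hence $u_j(0,-s^2)$ does not vanish for large $s$ in this range, and so it remains negative. This identifies the phases.

If $s_j'/\ell_j$ is bounded, the conclusion follows; in the unscaled case use (Q3).

Otherwise, the limit at scale $s_j'$ is a convex flow of entropy $\lambda_k$ that is not a rotation of $\Gamma_k$. Its density at the origin is therefore less than $\lambda_k$. Its tangent flow there is empty, a plane, or a cylinder $\Gamma_{k'}$ with $k'>k$. This tangent flow is a limit of $u_j$ at some scales $\ell_j\ll s_j''\ll s_j'$.

In the cylindrical case, repeat the argument from $s_j''$. This can happen only finitely often. In the other two cases, the limit at scale $\ell_j$ has entropy at most 1, and we conclude by unit-regularity or Lemma 2(i). ∎

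Consequently every blow-down of $u\in\mathcal C_k$ is a rotation of $\Gamma_k$, and $u(x,t)\to\pm1$ as $t\to\pm\infty$.

For $X$ in the band of $u\in\mathcal C$, let $r(X)$ be the least $r$ with $\Theta(X,r)=5/4$. Since $\Theta(X,r)\le Cr$, we have $r(X)\ge c>0$. Because $1<5/4<\lambda_{n-1}$, Lemma 4 has two consequences.

**(S1)** If $r(X_j)\le C\ell_j$, the limit about $X_j$ is a convex flow through the origin when $\ell_j\to\infty$. It is an element of $\mathcal C$ when $\ell_j$ is bounded.

**(S2)** Suppose the limit at scale $\ell_j\to\infty$ is a convex flow, and rescaled band points $X_j$ converge to $X$. Then $r(X_j)/\ell_j$ is bounded. It tends to zero if $X$ is singular, and is bounded below if $X$ is regular.

**Proposition 5.** *Every $u\in\mathcal C$ satisfies $u_t>0$.*

*Proof.* Call $\tau>0$ *bad* if $u(x,t+\tau)\le u(x,t)$ for some $u\in\mathcal C$ and some $(x,t)$ in its band. Let $\tau_*$ be the supremum of the bad numbers, or $0$ if there are none.

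We claim that $u\le u(\cdot,\cdot+\tau)$ for all $u\in\mathcal C$ and $\tau>\tau_*$. Suppose $u(x,t+\tau)\le s\le u(x,t)$ with $|s|\le\beta$. Choose $t'\le t$ with $u(x,t')=s$. Then $t+\tau-t'>\tau_*$ is bad, which is impossible. So the set $E$ of Lemma 1 is empty, and the claim follows.

Suppose $\tau_*>0$. Take bad $\tau_j\to\tau_*$, with corresponding $u_j$ and $X_j$, and put $\ell_j=r(X_j)+\sqrt{\tau_j}$. Take the limit about $X_j$, using (S1).

- If $\ell_j$ is bounded, the limit $u\in\mathcal C$ satisfies $u\le u(\cdot,\cdot+\tau_*)$, with equality at the origin. By the strong maximum principle, $u$ is time-periodic in the past. This contradicts $u\to-1$.
- If $\ell_j\to\infty$ and $\tau_j/\ell_j^2\to\theta>0$, then $(0,\theta)$ lies in the phase $+1$ of the limit. This contradicts badness.
- If $\ell_j\to\infty$ and $\tau_j/\ell_j^2\to0$, the origin is regular by (S2), and $H>0$ there. By Lemma 2, $\partial_tu_j>0$ on the band in $P_{c\ell_j}(X_j)$. This again contradicts badness.

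Hence $\tau_*=0$ and $u_t\ge0$. The strong maximum principle gives $u_t>0$. ∎

Thus $T_u$ is smooth on $\mathbb R^n\times[-\beta,\beta]$. Write $r_u(x,s)=r(x,T_u(x,s))$. We record three properties.

**(T1)** If $u_j\in\mathcal C$ converge at scale $\ell_j\to\infty$ to a convex flow, then $\ell^{-2}T_{u}(\ell x,s)\to\mathcal T(x)$ locally uniformly. Near regular points the gradients converge too.

This follows from (Q1) and Lemma 2. Conversely, suppose $u_j\in\mathcal C_k$ and $\ell^{-2}T_u(\ell x,0)\to\mathcal T_k$ uniformly on $B_1$. Then the limit is a convex flow whose density at the origin equals its entropy $\lambda_k$, so it is $\Gamma_k$.

**(T2)** $|\nabla T_u(x,s)|\le C\big(r_u(x_0,s_0)+|x-x_0|\big)$, with $C=C(n)$.

To see this, argue by contradiction and compactness. At scale $\ell=r_u(x_0,s_0)+|x-x_0|$, (S1) and (S2) give $r_u(x,s)\le C\ell$. At scale $r_u(x,s)$, (T1) or Proposition 5 gives $|\nabla T_u(x,s)|\le Cr_u(x,s)$.

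**(T3)** If $T_u-T_v\le\omega(1+|x|/\ell)^4$ with $\ell\ge c$ and $\omega\ge0$, then $v-u\le C\omega(1+|x|/\ell)^4$. In particular, $T_u$ determines $u$.

Indeed, where $u\le s\le v$ we have $v-u\le C(T_u-T_v)(x,s)$, since $u_t$ and $v_t$ are bounded. Now apply Lemma 1.

Finally, in the graphical setting of Proposition 3, the mean value theorem gives
$$(T_u-T_v)(x,s)=|\partial_nT_v(x^*,s)|\;G(P,s).\tag{5}$$
Here $x=(\xi,\gamma_u^s(P))$, and $x^*$ lies between the two $s$-levels over $P$.

## 5. The difference of two solutions

**Lemma 6.** *There is $\eta=\eta(n)>0$ with the following property. Let $u,v\in\mathcal C$ and $\rho>0$, and set*
$$F(x,s,e)=T_u(x,s)-T_v(x+\rho e,s),\qquad |e|\le1.$$
*Given $(x_0,s_0,e_0)$, put $\ell=\rho+r_u(x_0,s_0)+r_v(x_0,s_0)$. Then it is impossible that*
$$F(x,s,e)-F(x_0,s_0,e_0)\le\eta\rho\ell\,\big(1+|x-x_0|/\ell\big)^4\quad\text{for all }(x,s,e).\tag{6}$$

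*Proof.* Take a sequence satisfying (6) with $\eta\to0$. Translate so that $x_0=0$ and $T_u(0,s_0)=T_v(\rho e_0,s_0)=0$. By (T2), $|T_v(0,s_0)|\le C\rho\ell$. So (S1) applies to both solutions.

*Case 1: $\ell$ is bounded.* Then $v_j\to v_\infty\in\mathcal C$ and $\rho\to\bar\rho$. By (T3),
$$\Phi^e:=\rho^{-1}\big(v(x+\rho e,t)-u(x,t)\big)\le o(1)$$
on compact sets, for every $e$. The function $\Phi^{e_0}$ vanishes at the origin and solves a heat equation with bounded potential. By Harnack's inequality, $\Phi^{e_0}\to0$ locally uniformly in $\{t<0\}$.

Pass to the limit in $\Phi^e-\Phi^{e_0}$. For all $|e|\le1$ and $t<0$ we get
$$v_\infty(x+\bar\rho e,t)\le v_\infty(x+\bar\rho e_0,t)\ \text{ if }\bar\rho>0,\qquad (e-e_0)\cdot\nabla v_\infty\le0\ \text{ if }\bar\rho=0.$$
In both cases $\nabla v_\infty$ is everywhere a multiple of $e_0$. This is impossible for an element of $\mathcal C$.

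In the remaining cases $\ell\to\infty$ and $\rho/\ell\to\bar\rho$. The two limits are convex flows. Their arrival times satisfy $\mathcal T_u(x)\le\mathcal T_v(x+\bar\rho e)$, with equality at $(0,e_0)$. Hence
$$\nabla\mathcal T_u(0)=\nabla\mathcal T_v(\bar\rho e_0).\tag{7}$$

*Case 2: $\bar\rho>0$.* The convex set $\{\mathcal T_v\ge0\}$ contains the $\bar\rho$-neighbourhood of $\{\mathcal T_u\ge0\}$, and the two touch at $\bar\rho e_0$. In particular $\{\mathcal T_v\ge0\}$ has interior, so $\bar\rho e_0$ is a regular point. By (7), the origin is regular for $\mathcal T_u$, and the two mean curvatures have the same value $H>0$.

Let $\kappa_i\ge0$ be the principal curvatures of $\{\mathcal T_u=0\}$ at the origin. The touching gives
$$H\le\sum_i\frac{\kappa_i}{1+\bar\rho\kappa_i}<\sum_i\kappa_i=H,$$
a contradiction.

*Case 3: $\bar\rho=0$.* By (S2) and the choice of $\ell$, at least one limit is regular at the origin. By (7) both are, with the same normal. Use the graphical coordinates of Proposition 3, with $\delta=\rho$.

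Take $e=-\nabla\mathcal T_v/|\nabla\mathcal T_v|$ in (6) and use (T1). Near the origin this gives
$$T_u-T_v\le-\rho\ell\,(|\nabla\mathcal T_v|+o(1)).$$
The reverse inequality holds at $(0,s_0)$, where $T_u-T_v=T_v(\rho e_0,s_0)-T_v(0,s_0)$.

By (5) and (T3), Proposition 3(a) applies. Moreover $\bar g\le-\sqrt{1+|\nabla\gamma|^2}$, with equality at the origin. But
$$J\big(-\sqrt{1+|\nabla\gamma|^2}\big)=\sqrt{1+|\nabla\gamma|^2}\,|A|^2>0,$$
where $A$ is the second fundamental form. This contradicts $J\bar g\le0$. ∎

Let $p=2+1/n$ and
$$\mathcal P=\operatorname{span}\{1,\ x'_i,\ y_a,\ x_i'y_a,\ y_ay_b-\delta_{ab}|x'|^2/k\}.$$

**Theorem 7.** *Let $u_j\ne v_j$ in $\mathcal C_k$ both converge to $\Gamma_k$ at scale $R_j\to\infty$. Put*
$$D_j=T_{u_j}-T_{v_j},\qquad N_j(R)=\sup_{|x|\le R,\ |s|\le\beta}|D_j|.$$
*Then, along a subsequence, $N_j(R_j)>0$ and $|D_j(R_jx,s)|\le CN_j(R_j)(1+|x|)^p$. Moreover $D_j(R_jx,s)/N_j(R_j)$ converges to a nonzero $\psi\in\mathcal P$, locally uniformly on $\mathbb R^n\times[-\beta,\beta]$.*

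*Proof.* In Steps 1 and 2 we assume the growth bound, with $N=N_j(R_j)>0$. Note that $N=o(R^2)$.

*Step 1: convergence off the axis.* By (5) and (T3), Proposition 3(b) applies with $\delta=N/R$. So $D(Rx,s)/N\to\psi(x)$ locally uniformly in $\{x'\ne0\}$. The limit solves the linearization at $\mathcal T_k$ of the arrival time equation $\Delta\mathcal T-\mathcal T_{\nu\nu}=-1$, where $\nu=\nabla\mathcal T/|\nabla\mathcal T|$. With $\varrho=|x'|$, this linearization is
$$\frac k\varrho\psi_\varrho+\frac1{\varrho^2}\Delta_{S^k}\psi+\Delta_y\psi=0 .$$

Write the coefficient of a spherical harmonic of degree $l$ as $\varrho^{m_l}\varphi(y,t)$, where $t=-\varrho^2/2k$ and $m_l=l(l+k-1)/k$. Then $\varphi$ is caloric in $\{t<0\}$. By the growth bound, it is a polynomial of parabolic degree at most $p-m_l$. Since $m_0=0$, $m_1=1$ and $m_2=2+2/k>p$, we get $\psi\in\mathcal P$.

*Step 2: convergence at the axis.* Suppose this fails. After possibly exchanging $u$ and $v$, there are $\mu>0$, levels $s_j$, and points $x_j\to x_0\in\{x'=0\}$ with
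$$D(Rx_j,s_j)/N\ge\psi(x_0)+4\mu.$$
Choose $\Lambda$ so large that:

- $\psi-\Lambda|x-x_0|^4\le\psi(x_0)+\mu$ on $\bar B_1(x_0)$;
- $D(Rx,s)/N-\Lambda/16\le\psi(x_0)+\mu$ on $\bar B_1(x_0)$, for all $j$ and $s$.

Define $F$ as in Lemma 6, with $\rho=4\Lambda N/(\eta R)=o(R)$. Let $\Omega=\bar B_1(x_0)\cap\{|x'|\le\theta\}$. By (S2), $r_v=o(R)$ on bounded parts of the rescaled axis. So for $x\in\Omega$, (T2) gives
$$|F(Rx,s,e)-D(Rx,s)|\le C\rho(\theta+o(1))R\le\mu N,$$
provided $\theta$ is fixed small enough.

Maximize $F(Rx,s,e)/N-\Lambda|x-x_0|^4$ over $x\in\Omega$, $|s|\le\beta$ and $|e|\le1$. The maximum is at least $\psi(x_0)+4\mu-o(1)$. At points with $|x-x_0|\ge1/2$, and at points that stay away from the axis, the value is at most $\psi(x_0)+2\mu+o(1)$. Hence the maximizers $(\hat x,\hat s,\hat e)$ satisfy $|\hat x-x_0|<1/2$ and $\hat x'\to0$. By (S2),
$$\ell:=\rho+r_u(R\hat x,\hat s)+r_v(R\hat x,\hat s)=o(R).$$

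Put $\hat F=F(R\hat x,\hat s,\hat e)$. For $x\in\Omega$, maximality gives
$$F(Rx,s,e)-\hat F\le4\Lambda N|x-\hat x|=\eta\rho\,|Rx-R\hat x| .$$
For $x\notin\Omega$ we have $|x-\hat x|\ge\theta/2$. For large $j$, the growth bound and (T2) then give
$$F(Rx,s,e)-\hat F\le C\rho R(1+|x|)^3\le\eta\rho\ell\,\big(|Rx-R\hat x|/\ell\big)^4 .$$
So (6) holds, contradicting Lemma 6.

*Step 3: the growth bound.* By (T2), $N_j(R)=O_j(R^2)$, and by (T3), $D_j\not\equiv0$. Hence $N_j(R)/R^p$ attains a positive maximum on $[R_j,\infty)$, at some $R_j'$. The growth bound holds at scale $R_j'$.

By monotonicity of $\Theta$, both sequences converge at scale $R'_j$ to rotations of $\Gamma_k$. Then $D_j(R'_jx,s)/N_j(R'_j)$ converges locally uniformly to a nonzero polynomial $\psi$ of degree at most two. If the two cylinders coincide, this follows from Steps 1 and 2. If they differ, it follows from (T1).

Suppose $R_j'/R_j\to\infty$. Maximality then gives $\sup_{B_\theta}|\psi|\le\theta^p$ for all $\theta<1$. This is impossible, since $p>2$. So $R_j'/R_j$ is bounded, both cylinders are $\Gamma_k$, and the theorem follows. ∎

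Let $\Pi_RT$ denote the $L^2(B_1)$-projection of $R^{-2}T(Rx,0)$ onto $\mathcal P$. Theorem 7 immediately gives the following.

**Corollary 8.** *If $u_j,v_j\in\mathcal C_k$ converge to $\Gamma_k$ at scale $R_j\to\infty$ and $\Pi_{R_j}T_{u_j}=\Pi_{R_j}T_{v_j}$, then $u_j=v_j$ for all large $j$.*

## 6. Proof of Theorem A

### 6.1. Symmetry and the sphere

Let $u\in\mathcal C_k$ converge to $\Gamma_k$ at scales $R_j$. For $a\in\mathbb R^{k+1}$ and a linear map $M:\mathbb R^{n-1-k}\to\mathbb R^{k+1}$, define the rigid motion
$$g(x)=\exp\begin{pmatrix}0&M\\-M^T&0\end{pmatrix}x+R_j(a,0).$$
Consider the component of $\Pi_{R_j}(T_u\circ g)$ in $\operatorname{span}\{x_i',x_i'y_a\}$, as a function of $(a,M)$. It converges locally uniformly to the corresponding function for $\mathcal T_k$. That function vanishes at $0$, and its derivative $(a,M)\mapsto-x'\cdot(a+My)/k$ is invertible. By degree theory there are zeros $(a_j,M_j)\to0$.

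The solutions $u_j=u\circ g_j$ still converge to $\Gamma_k$, and $\Pi_{R_j}T_{u_j}$ is $O(k+1)$-invariant. Apply Corollary 8 to $u_j$ and $u_j\circ O_j$, for arbitrary $O_j\in O(k+1)$. It shows that $u_j$ is $O(k+1)$-invariant for large $j$.

Fix such a $j$. The blow-downs of $u_j$ form a connected set of invariant cylinders, one of which is close to $\Gamma_k$. Since $\Gamma_k$ is isolated among invariant cylinders, it is the only blow-down. With Proposition 5, this proves part 1.

Let $k=n-1$, and take two radial elements of $\mathcal C_k$, both vanishing at $(0,0)$. If they were distinct, Theorem 7 would produce a nonzero radial affine function vanishing at the origin. So they coincide.

The solution of [dPG1] equals $w(|x|-\rho(t))+o(1)$ uniformly as $t\to-\infty$, with $\rho(t)\sim\sqrt{-2(n-1)t}$. By Lemma 1 and interior estimates, it belongs to $\mathcal C_{n-1}$. This proves part 2.

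### 6.2. Necks: two alternatives

From now on $k=n-2$ and $q=y^2-|x'|^2/k$. Let $u\ne v$ in $\mathcal C_k$ be radial in $x'$ and vanish at $(0,0)$. We claim that, as $R\to\infty$,
$$\frac{D(R\,\cdot)}{N(R)}\to\pm y,\quad N(R)=R^{1+o(1)},\qquad\text{or}\qquad \frac{D(R\,\cdot)}{N(R)}\to\pm q,\quad N(R)=R^{2+o(1)}.\tag{8}$$

By Theorem 7, every subsequential limit has the form $by+aq$. Let $\kappa(R)\in[0,\infty]$ be the absolute ratio of the coefficients of $q$ and $y$ in $\Pi_RD$. If $\kappa(R_j)\to\kappa$, then $\kappa(\theta R_j)\to\theta\kappa$ uniformly for $\theta\in[1,2]$. So either $\kappa(R)\to0$ or $\kappa(R)\to\infty$. The sign is fixed by continuity, and $N(2R)/N(R)$ tends to $2$ or $4$. This proves (8).

Now let $u\neq Z$, and apply (8) with $v=Z$.

### 6.3. The linear alternative gives a wave

Fix $h\in\mathbb R$ and put $D_h=T_u(\cdot+he_n,\cdot)-T_u-c_h$, with $c_h$ chosen so that $D_h(0,0)=0$. The level sets of $Z$ are invariant in $y$. So (4) and (5), applied to the pair $(u,Z)$, give
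$$|D_h|\le C_h\big(N(R)R^{-1/2}+1\big)=R^{1/2+o(1)}\quad\text{on }B_{cR}(Re_1).$$
If $D_h\not\equiv0$, then (8) shows that its supremum on this ball is at least $R^{1-o(1)}$. Hence $D_h\equiv0$.

The constant $c_h$ is continuous and additive in $h$. It is not identically zero, because $D$ depends on $y$. Thus $c_h=h/c$ and $u=U(|x'|,y-ct)$. After a reflection, $c>0$.

For two such waves of the same speed, the difference of the arrival times is independent of $y$. By (8), the waves agree up to translation.

### 6.4. The quadratic alternative gives an oval

Let $\varepsilon=N(R)/R^2$, and let $a(R)=\pm\varepsilon$ according to the sign in (8). Then $\varepsilon\to0$, $\varepsilon=R^{-o(1)}$ and $a(2R)/a(R)\to1$. We determine $a$.

Consider the region $|y|\le4\varepsilon^{-1/10}R$, $-5R^2\le t\le-R^2/2$. By the growth bound of Theorem 7, $D=o(R^2)$ for $|x|\le C\varepsilon^{-1/10}R$. So throughout this region $u$ is close to $\Gamma_k$ at scale $R$, and Lemma 2 applies uniformly. The radius $\rho(y,t)$ of the nodal set of $u$ satisfies
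$$\rho_t=\frac{\rho_{yy}}{1+\rho_y^2}-\frac k\rho+O(R^{-1-\vartheta}),\qquad |\rho_y|+R|\rho_{yy}|\to0.$$
So does the radius $\rho_Z(t)$ of the nodal set of $Z$.

The difference $\rho-\rho_Z$ is $O(\varepsilon R(1+|y|/R)^3)$. It solves a linear uniformly parabolic equation with error $O(R^{-1-\vartheta})$. In a slightly smaller region, interior $L^p$ estimates give
$$|\rho_y|\le C\varepsilon(1+|y|/R)^3.$$
They also give compactness of $\rho_y/\varepsilon$ at scale $R$. So for bounded $y/R$, the function $Y=\rho^2-\rho_Z^2$ satisfies
$$Y=2ka(y^2+2t)+o(\varepsilon R^2),\qquad \rho_y^2=2ka^2y^2/|t|+o(\varepsilon^2).$$
Throughout the region,
$$Y_t-Y_{yy}=-(2+o(1))\rho_y^2+O(R^{-\vartheta}).$$

Let $K=(4\pi|t|)^{-1/2}e^{-y^2/4|t|}$. Let $\chi$ be a cutoff equal to 1 on $[-1,1]$ and supported in $[-2,2]$. Define
$$I(R)=\int (YK_{yy})(y,-R^2)\,\chi(\varepsilon^{1/10}y/R)\,dy=(4k+o(1))\,a(R).$$
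The function $K_{yy}$ solves the backward heat equation, and $\int y^2K_{yy}\,dy=2$. All cutoff errors are $O(\exp(-c\varepsilon^{-1/5}))$, and $R^{-\vartheta}=o(\varepsilon^2)$. Integrating over $-4R^2\le t\le-R^2$ therefore gives
$$I(R)-I(2R)=-(8k\log4+o(1))\,a^2 .$$
Hence $1/I(2R)-1/I(R)\to-(\log2)/k$, and so $a(R)\sim-1/(4\log R)$.

This is (1). It implies that $T_u\to-\infty$ as $|x|\to\infty$, so the sets $\{u(\cdot,t)\le0\}$ are compact.

For large $R$, the coefficient of $y$ in $\Pi_R\big(T_u(\cdot+y_0e_n)\big)$ has opposite signs at $y_0=R$ and $y_0=-R$. It therefore vanishes for some $y_0$ in between. Corollary 8, applied to this translate and its reflection, shows that $u$ is even about $y=y_0$. Thus a translate of $u$ is an oval.

### 6.5. The ovals form an arc

Let $\mathcal K$ be the set of $u\in\mathcal C_{n-2}\cup\mathcal C_{n-1}$ that are radial in $x'$, even in $y$, and vanish at $(0,0)$. By the above, $\mathcal K$ consists of $S_n$, $Z$ and the ovals. It is compact by Lemma 4, since its limit points cannot be $\pm1$ or planar.

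*A continuum from $Z$ to $S_n$.* For $a\in[0,1]$ let $E_a=\{|x'|^2+ay^2<1\}$. Let $u_{j,a}$ be the solution with initial data $w(d)$, where $d$ is the signed distance to $\partial(jE_a)$, negative inside. The level sets of $d$ are convex, so the entropies are uniformly bounded.

If $a_j\to a$, then at scale $j$ the solutions $u_{j,a_j}$ converge with multiplicity one to the classical flow of $\partial E_a$ [Ch, I]. This flow reaches the origin at its extinction time $t_a\le1/2$. Its tangent flow there is a sphere if $a>0$ [H], and $\Gamma_k$ if $a=0$.

So for large $j$ we have $u_{j,a}(0,0)<0<u_{j,a}(0,j^2)$ for all $a$. Hence the set
$$\{(a,t)\in[0,1]\times[0,j^2]:u_{j,a}(0,t)=0\}$$
contains a continuum joining $a=0$ to $a=1$. If $(a_j,t_j)$ lies in it and $a_j\to a$, then $t_j/j^2\to t_a$. The translates $u_{j,a_j}(\cdot,t_j+\cdot)$ then converge to the tangent flow at suitable scales $1\ll s_j\ll j$. By Lemma 4, their unscaled limits lie in $\mathcal K$.

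A Hausdorff limit of these continua of translates is a continuum $\mathcal K'\subset\mathcal K$. It contains a $y$-independent solution, which is $Z$, and a radial solution, which is $S_n$. In particular, ovals exist.

*Every oval lies in $\mathcal K'$.* Put
$$L_R(u)=R^{-2}T_u(Re_n,0),\qquad \operatorname{dist}_R(u,v)=R^{-2}\sup_{|x|\le R,\,|s|\le\beta}|T_u-T_v|.$$
Let $\mathcal K_R=\{u\in\mathcal K:\operatorname{dist}_R(u,Z)\le\epsilon\}$. For a small fixed $\epsilon$ and all large $R$, we have $S_n\notin\mathcal K_R$ and
$$\operatorname{dist}_R(u,v)\le2|L_R(u)-L_R(v)|\quad\text{on }\mathcal K_R,\tag{9}$$
and $L_R$ is injective on $\mathcal K_R$. This follows from Theorem 7 by contradiction: the only possible limits are $\pm q$, and $q(e_n)=\sup_{B_1}|q|=1$.

Also $L_R\le\epsilon/4$ on $\mathcal K$ for large $R$. Indeed, any large-scale limit of elements of $\mathcal K$ is a centrally symmetric convex flow through $(0,0)$. Such a flow becomes extinct at time $0$.

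Let $u$ be an oval. By (1), we can choose $R$ so large that $u\in\mathcal K_R$ and $-\epsilon/2<L_R(u)<0=L_R(Z)$. Since $\mathcal K'$ is a continuum, the component of $Z$ in $\mathcal K'\cap\mathcal K_R$ contains a point $v$ with $\operatorname{dist}_R(v,Z)=\epsilon$. By (9) and the upper bound on $L_R$, we have $L_R(v)\le-\epsilon/2$. So $L_R$ takes the value $L_R(u)$ on this component. By injectivity, $u\in\mathcal K'$. Hence $\mathcal K=\mathcal K'$.

*$\mathcal K$ is an arc.* With $u$ and $R$ as above, the set $\{v\in\mathcal K_R:L_R(v)>L_R(u)\}$ is open in $\mathcal K$, by (9). It is closed in $\mathcal K\setminus\{u\}$, by injectivity. It contains $Z$ but not $S_n$. So every oval is a cut point of $\mathcal K$. By Moore's theorem, a metric continuum with at most two non-cut points is an arc with these points as endpoints.

### 6.6. Waves of every speed

Let $U$ be a wave of [CGHNR] with speed $c>0$. Thus $U_y>0$ and $U\to\pm1$ as $y\to\pm\infty$. It remains to show that $u=-U(|x'|,y-ct)$ belongs to $\mathcal C_k$.

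We have $u_t>0$, and $u\to\pm1$ locally as $t\to\pm\infty$. For any bounded Lipschitz domain $\Omega$, (Q1) gives
$$\sigma\frac{d}{dt}\mu_t(\Omega)\le\int_{\partial\Omega}u_t|\nabla u|\le\int_{\partial\Omega}u_t\sqrt{2W(u)} .$$
Integrating from $t=-\infty$ yields $\mu_t(\Omega)\le\mathcal H^{n-1}(\partial\Omega)$. In particular $\lambda(u)<\infty$.

Any blow-down is invariant under rotations of $x'$ and translations in $y$. It is therefore $m\Gamma_k$ for some integer $m\ge0$. Taking $\Omega$ to be a thin shell gives $m\le2$. The phases on the two sides differ, so $m$ is odd. Hence $m=1$. This completes the proof of Theorem A. ∎

The last argument uses only symmetry, monotonicity and the limits $\pm1$. So for $n\ge3$, an axially symmetric monotone wave joining $\pm1$ is determined by its speed up to translation, with no entropy assumption.

## 7. Proof of Corollary B

Let $n\le3$ and $\lambda(u)<2$, and let $\Sigma$ be the time $-1$ slice of a blow-down. All its densities are less than 2. If it had a singular point, some iterated tangent cone would be a triple junction. This is impossible, because the phase changes across each of the three sheets. So $\Sigma$ is smooth and embedded, with multiplicity one. By Lemma 2(i), it is neither empty nor flat.

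1. For $n=2$, $\Sigma$ is a circle, by the Abresch–Langer theorem.
2. By [BW], a nonflat smooth self-shrinker in $\mathbb R^3$ of entropy at most $\lambda_1+\delta_0$ is a sphere or a cylinder.
3. If $\partial_3u>0$, the normal of $\Sigma$ satisfies $\nu_3\ge0$. If $\nu_3\equiv0$, then $\Sigma$ splits off a line and is a cylinder. Otherwise $\nu_3$ is a positive eigenfunction of the stability operator, with eigenvalue $1/2$. Then $H$ cannot change sign, and $\Sigma$ is a sphere or a cylinder [CM, §§9–10].

Theorem A applies in each case. In the third case, note that spheres, cylinders and ovals are not strictly monotone in any space direction. ∎
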